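\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theoremp}{Theorem}
\newtheorem*{propositionp}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
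\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Tf}{T_{\mathrm{f}}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\Abar}{\overline{A}}
\newcommand{\Xhat}{\widehat{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}

\title{Rees algebras of Coulomb branches and Seiberg--Witten integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply-connected complex semisimple group, and let $N$ be a representation whose Dynkin indices are at most those of the adjoint representation. We construct a Seiberg--Witten integrable system for every such pair. It is a variety with symplectic singularities, with a projective Lagrangian fibration over affine space whose periods are given by the one-loop prepotential and an instanton series. We glue it from the Rees algebras of three-dimensional Coulomb branches, one for each face of a subdivided alcove. When the pair is asymptotically free, the gluing is unique and the result is algebraic in the masses and couplings.
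\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $G$ be a simply-connected complex semisimple group of rank $r$, with maximal torus $T$ and Weyl group $W$, and let $N$ be a representation of $G$. The Coulomb branch $\cM(G,N)$ of Braverman, Finkelberg, and Nakajima \cite{BFN} is an affine symplectic variety with an integrable system
\[\cM(G,N)\longrightarrow \ft/W\]
whose general fiber is the dual torus $T^\vee$. They proposed to compactify the fibers by a Rees construction \cite[Remark 3.7]{BFN}. When $N=0$ the Coulomb branch is a universal centralizer \cite{BFM}, and B\u{a}libanu studied this compactification in both its additive \cite{Bal1} and its multiplicative \cite{Bal2} form. She showed that it is log-symplectic, so the symplectic form has poles along the boundary.

Four-dimensional gauge theory predicts that the fibers can be made compact without creating poles. According to Seiberg and Witten \cite{SW1,SW2} and Donagi and Witten \cite{DW}, the $\mathcal N=2$ theory defined by $(G,N)$ is solved by a \emph{proper} Lagrangian fibration over $\ft/W$, which degenerates to $\cM(G,N)$ in a three-dimensional limit \cite{SW3}. These systems have been found one family at a time: as Toda lattices \cite{GKMMM,MW}, as Hitchin systems \cite{DW,GMN}, as moduli of monopoles and instantons \cite{NP}, or from fibrations by simple surface singularities \cite{TT}. The classification of Bhardwaj and Tachikawa \cite{BT} contains theories for which no solution is recorded, and we know of no earlier definition that applies to a general pair $(G,N)$. We give such a definition, in which the Rees algebras are the coordinate charts.

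\subsection*{The pure setting}
When $N=0$, the Coulomb branch is a completion of the open Toda lattice \cite{Kos,BFM}, and the Seiberg--Witten system is a periodic Toda lattice \cite{GKMMM,MW}. (See \cite{JY} for recent work relating the latter to multiplicative centralizers.) For $G=SL_2$ it is the family of elliptic curves
\[w^2=4t^2y^3+uy^2+4t^2y\]
over the $u$-line, where $t^4$ is the coupling. Near $y=0$, the substitution $u'=u+4t^2y$ turns this equation into
\[w^2=u'y^2+4t^2y,\]
which is the Rees degeneration of $\cM(SL_2,0)$. The same happens near $y=\infty$. So the system is covered by two Rees algebras, one for each vertex of the alcove. The substitution preserves the symplectic form but not the integrable system of the Coulomb branch. For general $(G,N)$ no equation is available, and we find the substitutions by deformation theory.

\subsection*{Summary of results}
Let $G_1,\ldots,G_s$ be the simple factors of $G$, and let $\Lambda$ be the cocharacter lattice of $T$. Let $\Tf$ be a torus which acts on $N$ and commutes with $G$. Its Lie algebra $\ff$ is the space of \emph{masses}. Let $\kappa_i$ be the invariant form of $G_i$ for which short coroots have square length $2$. The Dynkin indices $I_i$ and the dual Coxeter numbers $h_i^\vee$ are determined by the identities on $\ft$
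\[\sum_{\text{weights of }N}\chi\otimes\chi=\sum_iI_i\kappa_i,\qquad \sum_{\text{roots of }G_i}\alpha\otimes\alpha=2h_i^\vee\kappa_i.\]
The coefficients of the beta function are
\[\beta_i=2h_i^\vee-I_i.\]
The gauge theory is expected to exist exactly when all $\beta_i\geq0$, and it is \emph{asymptotically free} when all $\beta_i>0$. We introduce Rees parameters $t=(t_0,\ldots,t_s)$ and \emph{couplings}
\[q_i=t_0^{I_i}\,t_i^{2h_i^\vee},\qquad 1\leq i\leq s.\]
Write $q_c$ for the list of those $q_i$ with $\beta_i=0$. Let $R\subset\C[\ff][[t]]$ be the subring generated by $\C[\ff][t]$ and $\C[[q_c]]$.

The affine hyperplanes on which a root or a weight is integral cut the fundamental alcove into faces. For a point $\phi$ of a face $F$, let $G_F$ be the centralizer of $\exp(2\pi i\phi)$ and let $N_F\subset N$ be its fixed space. Our main result combines Theorem \ref{thm:glue}, Proposition \ref{prop:periods}, and Theorem \ref{thm:main}.

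\begin{theoremp}
Suppose that $\beta_i\geq0$ for all $i$. There is a scheme $\cX$ with an $R$-linear Poisson bracket and a flat projective morphism $\pi\colon\cX\to\mathbb{A}^r_R$ with the following properties.
\begin{enumerate}[label=\upshape(\alph*)]
\item The completion of $\cX$ along $t=0$ is glued from the completed Rees algebras of the Coulomb branches $\cM(G_F,N_F)$ by homogeneous Hamiltonian transformations. Such a gluing is unique up to a change of couplings $q_i\mapsto q_ie^{f_i(q_c)}$.
\item Let $X$ be the fiber of $\cX$ over a geometric point of $\Spec R$ where $t_0\cdots t_s\neq0$. Then $X$ is an irreducible variety of dimension $2r$ with symplectic singularities, and it is \'etale locally isomorphic to the Coulomb branches $\cM(G_F,N_F)$ with the given masses. The map $X\to\mathbb{A}^r$ is a Lagrangian fibration whose general fiber is an abelian variety.
\item Away from the root hyperplanes, the completion of $\cX$ is the quotient of a formal model of $\ft\times T^\vee$ by $W\ltimes\Lambda$. An element $\mu\in\Lambda$ multiplies the character $\lambda$ of $T^\vee$ by $\exp(\partial_\lambda\partial_\mu\cF)$, where at $a\in\ft$
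\[\cF=\frac12\sum_i\kappa_i(a,a)\log q_i+\frac12\sum_\chi\chi^2\Big(\log\chi-\frac32\Big)-\frac12\sum_\alpha\alpha^2\Big(\log\alpha-\frac32\Big)+\sum_{0\neq n\in\N^s}q^n\cF_n.\]
The differential of $\cF_n$ along $\ft$ is rational and $W$-invariant, with poles only on the root hyperplanes. Its coefficients are homogeneous of degree $1-n\cdot\beta$ on $\ft\oplus\ff$.
\item If all $\beta_i>0$, then $R$ is a polynomial ring, and the varieties $X$ form a canonical algebraic family over the space $\ff\times(\C^*)^s$ of masses and couplings.
\end{enumerate}
\end{theoremp}

The first three sums in (c) are the classical and one-loop prepotential of the gauge theory. The theorem applies uniformly to exceptional groups, to spinor and higher tensor representations, and to products of simple groups coupled in any way that the beta function allows.

The local input is a description of an arbitrary Coulomb branch near infinity. It extends Kostant's Toda chart to all $N$, and we prove it as Proposition \ref{prop:split}.

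\begin{propositionp}
If $F$ lies in the closure of $F'$, then a Hamiltonian transformation identifies the completed Rees algebra of $\cM(G_{F'},N_{F'})$ with a localization of the completed Rees algebra of $\cM(G_F,N_F)$.
\end{propositionp}

The obstruction to choosing these identifications compatibly is a $2$-form on $\ft/W$. When all $\beta_i\geq0$, its degree is too small for it to be nonzero.

Several ideas here have earlier sources. The reduction of the theory on a circle to three-dimensional theories, according to its holonomy, is the physical picture of \cite{SW3}. The uniformization in (c) is Mumford's \cite{Mum}, and its analogue for abelian gauge groups is the hypertoric Hitchin system of Hausel and Proudfoot, studied in \cite{GM}. Smoothing a union of toric varieties order by order is the method of Kontsevich and Soibelman \cite{KS} and of Gross and Siebert \cite{GS}. The twist by Euler classes in (C4) below is Teleman's \cite{Tel}.

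We do not compare $\cF$ with the prepotential obtained from instanton counting \cite{Nek,NO,NY,BE}, and we do not construct a hyperk\"ahler metric. We do not treat half-hypermultiplets or $K$-theoretic Coulomb branches. For a factor with $\beta_i=0$, the dependence on $q_i$ is formal.

\subsection*{Outline}
Section \ref{sec:coulomb} lists the properties of Coulomb branches that we use. In Section \ref{sec:rees} we attach a Rees algebra to each face and compare the algebras of incident faces. Their reductions at $t=0$ cover a projective scheme over $(\ft\oplus\ff)/W$, whose cohomology we compute in Section \ref{sec:special}. In Section \ref{sec:glue} we glue the Rees algebras and find the periods. In Section \ref{sec:sw} we algebraize the result, describe its fibers, and recover the curve of Seiberg and Witten for $SL_2$.

\section{Coulomb branches}
\label{sec:coulomb}
We use Coulomb branches only through their abelianization, which we recall from \cite{BFN}. We then show that, away from the root hyperplanes, a Poisson algebra of this kind is determined by its leading terms.

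\subsection{Abelianization}
Let $S=\C[\ft\oplus\ff]$ and let $K$ be its fraction field. The group algebra $K[\Lambda]$ has basis $x^\lambda$, and we call $\lambda$ the \emph{charge} of $x^\lambda$. It is a Poisson algebra with
\[\{x^\lambda,f\}=(\partial_\lambda f)\,x^\lambda,\qquad\{x^\lambda,x^\mu\}=\{f,f'\}=0\qquad\text{for }f,f'\in K.\]

Let $H$ be a connected reductive group with maximal torus $T$ and Weyl group $W_H$, and let $M$ be a representation of $H\times\Tf$. We view the roots $\alpha$ of $H$ and the weights $\chi$ of $M$, listed with multiplicity, as elements of $S$. Put
\[e(\lambda)=\prod_\chi\chi^{\max(0,-\chi(\lambda))}\Big/\prod_\alpha\alpha^{\max(0,-\alpha(\lambda))}.\]
For each dominant $\lambda$, with stabilizer $W_\lambda\subset W_H$, fix a homogeneous basis of $S^{W_\lambda}$ over $S^{W_H}$. For $f$ in this basis put
\[n_{\lambda,f}=\sum_{w\in W_H/W_\lambda}w\big(f\,e(\lambda)\,x^\lambda\big).\]
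These elements form a basis of $K[\Lambda]$ over $K$.

Let $A=A(H,M)$ be the Coulomb branch algebra with masses in $\ff$, and let $\cM(H,M)=\Spec A$. Localization to torus fixed points, followed by pullback to the zero section, embeds $A$ in $K[\Lambda]^{W_H}$. The image has the following properties.
\begin{enumerate}[label=(C\arabic*),leftmargin=32pt]
\item \cite[Sections 3 and 5]{BFN} $A$ is a Poisson subalgebra containing $S^{W_H}$. It is graded by polynomial degree, with $x^\lambda$ in degree zero, and also by the quotient of $\Lambda$ by the coroot lattice of $H$.
\item \cite[Section 6]{BFN} $A$ has a basis over $S^{W_H}$ of elements
\[m_{\lambda,f}=n_{\lambda,f}+\sum_\mu c_\mu x^\mu,\qquad c_\mu\in K,\]
where the dominant conjugate of each $\mu$ is strictly less than $\lambda$ in the dominance order.
\item \cite[Section 5]{BFN} Let $\nu\in\Lambda$ have centralizer $L\subset H$ and fixed space $M^\nu\subset M$. Let $\delta_\nu$ be the product of the roots and weights which are nonzero on $\nu$. Then
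\[A(H,M)\subset A(L,M^\nu)[1/\delta_\nu].\]
\item Let $U$ be a representation of $H\times\Tf$ whose weights $\psi$ are nonzero, and let $d$ be their product. Then $x^\lambda\mapsto\prod_\psi\psi^{\psi(\lambda)}\,x^\lambda$ is an automorphism of $A[1/d]$.
\item Every geometric fiber of $\cM(H,M)\to\ff$ has symplectic singularities in the sense of \cite{Bea}, with symplectic form inverse to the Poisson bracket.
\end{enumerate}

Property (C3) is the localization theorem for the fixed points of $\nu$. For (C4), consider a Schubert variety in the affine Grassmannian of $H$, with loop variable $\zeta$. For large $n$ it carries the equivariant vector bundles $\zeta^{-n}U[[\zeta]]/gU[[\zeta]]$ and $gU[[\zeta]]/\zeta^nU[[\zeta]]$. Cap product with their Euler classes preserves $A$, and it multiplies $x^\lambda$ by $\prod_\psi\psi^{n\pm\psi(\lambda)}$. For the fiber over $0$, property (C5) is Bellamy's theorem \cite{Bel}. By the localization theorem \cite[Section 5]{BFN}, any other fiber is \'etale locally isomorphic, over a point $p\in\ft\oplus\ff$, to the zero fiber for the pair $(Z_H(p),M^p)$.

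\subsection{Regularity away from the roots}
\begin{lemma}
\label{lem:reg}
Let $\ell\colon\Lambda\to\N$ be $W_H$-invariant. Let $A'\subset K[\Lambda]^{W_H}$ be a Poisson subalgebra containing $S^{W_H}$. Suppose that $A'$ is spanned over $S^{W_H}$ by elements $m'_{\lambda,f}$ such that $m'_{\lambda,f}-n_{\lambda,f}$ involves only charges $\mu$ with $\ell(\mu)<\ell(\lambda)$. If $\fp\subset S$ is a height-one prime containing no root of $H$, then
\[S_\fp A'=\bigoplus_\mu S_\fp\, e(\mu)\,x^\mu.\]
\end{lemma}
\begin{proof}
The module $S_\fp A'$ is stable under $\{-,f\}$ for $f\in S^{W_H}$. This operator is $K$-linear and multiplies $x^\mu$ by $\partial_\mu f$. The Jacobian of the basic invariants is a product of roots, so for $\mu\neq\mu'$ there is an $f$ with $\partial_\mu f-\partial_{\mu'}f\notin\fp$. Therefore $S_\fp A'$ is graded by charge.

It contains $e(\mu)x^\mu$, because $e(\mu)x^\mu$ is a component of an $S^{W_H}$-combination of the $m'_{\lambda,f}$ with $\lambda$ conjugate to $\mu$. Conversely, write a nonzero element $cx^\mu\in S_\fp A'$ as an $S_\fp$-combination of the $m'_{\lambda,f}$, and keep only the terms for which $\ell(\lambda)$ is largest. The corresponding combination of the $n_{\lambda,f}$ is nonzero, so it equals $cx^\mu$. Hence $c\in S_\fp\,e(\mu)$.
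\end{proof}

By (C2), the lemma applies to $A(H,M)$ itself, with $\ell(\lambda)=\sum_\alpha\max(0,-\alpha(\lambda))$.

\section{Rees algebras over the alcove}
\label{sec:rees}
In this section we place the Rees algebras of all the pairs $(G_F,N_F)$ inside one ring. We then prove that the algebras of incident faces agree up to a Hamiltonian transformation. No assumption on the $\beta_i$ is needed here.

\subsection{Faces and coordinates}
Let $\Psi$ be the list consisting of the roots of $G$ and of the weights of $N$ which are nonzero on $\ft$. A root which is also a weight is listed in both roles. Put
\[\theta_\chi=t_0\,\chi\quad\text{for a weight }\chi,\qquad\theta_\alpha=t_i/\alpha\quad\text{for a root }\alpha\text{ of }G_i.\]
The hyperplanes $\chi(\phi)=n$, for $\chi\in\Psi$ and $n\in\Z$, cut $V=\Lambda\otimes\mathbb{R}$ into relatively open rational polytopes, which we call \emph{faces}. We write $F\leq F'$ if $F\subset\overline{F'}$. The group $\Waff=W\ltimes\Lambda$ permutes the faces. Let $\cP$ be the finite poset of faces in the closed fundamental alcove, which is a strict fundamental domain for $\Waff$. If $F$ and $wF$ lie in the closure of a common face, then $w$ fixes $F$ pointwise.

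Fix a face $F$ and a point $\phi\in F$, and let $\Psi_F=\{\chi\in\Psi\mid\chi(\phi)\in\Z\}$. Since $G$ is simply-connected, $G_F$ is connected, and its Weyl group is the stabilizer $W_F\subset\Waff$ of $F$. The list $\Psi_F$ consists of the roots of $G_F$ and the weights of $N_F$ in $\Psi$. Their kernels define a fan $\Sigma_F$ whose cones correspond to the faces $F'\geq F$. Given such an $F'$, we always denote by $\nu\in\Lambda$ a vector in the relative interior of its cone. Then $G_{F'}$ is the centralizer of $\nu$ in $G_F$, and $N_{F'}=N_F^\nu$.

In the ring $K[t^{\pm1}][\Lambda]$ define
\begin{equation}
\label{eq:xy}
x_F^\lambda=x^\lambda\prod_{\chi\in\Psi}\theta_\chi^{\lfloor\chi(\phi)\rfloor\chi(\lambda)},\qquad
y_F^\lambda=x_F^\lambda\prod_{\chi\in\Psi_F}\theta_\chi^{\max(0,-\chi(\lambda))}=t^{\ell_F(\lambda)}e_F(\lambda)\,x_F^\lambda.
\end{equation}
Here $e_F$ is the function $e$ of the pair $(G_F,N_F)$, and the last equality defines $\ell_F(\lambda)\in\N^{s+1}$. We write $|n|$ for the sum of the entries of a multi-index $n$. The substitution $x^\lambda\mapsto x_F^\lambda$ is Poisson, because $\partial_\mu\log(x_F^\lambda/x^\lambda)$ is symmetric in $\lambda$ and $\mu$.

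Let $W$ act on $K[t^{\pm1}][\Lambda]$ as usual, and let $\mu\in\Lambda$ act $K[t^{\pm1}]$-linearly by
\begin{equation}
\label{eq:pert}
x^\lambda\longmapsto x^\lambda\prod_{\chi\in\Psi}\theta_\chi^{\chi(\lambda)\chi(\mu)}
=x^\lambda\,\prod_iq_i^{\kappa_i(\lambda,\mu)}\,\frac{\prod_{\text{weights}}\chi^{\chi(\lambda)\chi(\mu)}}{\prod_{\text{roots}}\alpha^{\alpha(\lambda)\alpha(\mu)}}.
\end{equation}
This is a Poisson action of $\Waff$. An element $w$ sends $x_F^\lambda$ to $x_{wF}^{w\lambda}$ and $y_F^\lambda$ to $y_{wF}^{w\lambda}$, where it acts on $\lambda$ through its linear part. We let $A_F$ be the image of $A(G_F,N_F)$ under the substitution $x^\lambda\mapsto x_F^\lambda$. From now on $n_{\lambda,f}$ and $m_{\lambda,f}$ are written in the variables of the face under consideration.

Two formulas follow directly from \eqref{eq:xy}. For $\lambda,\mu\in\Lambda$ and $F\leq F'$,
\begin{equation}
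\label{eq:prod}
y_F^\lambda\,y_F^\mu=y_F^{\lambda+\mu}\prod_{\substack{\chi\in\Psi_F\\ \chi(\lambda)\chi(\mu)<0}}\theta_\chi^{\min(|\chi(\lambda)|,|\chi(\mu)|)},\qquad
y_F^\lambda=y_{F'}^\lambda\prod_{\substack{\chi\in\Psi_F\\ \chi(\lambda)\chi(\nu)<0}}\theta_\chi^{|\chi(\lambda)|}.
\end{equation}

The diagonalizable group
\[\TT=\big\{(z,\tau_0,\ldots,\tau_s)\in(\C^*)^{s+2}\ \big|\ q_i(\tau)=z^{\beta_i}\text{ for all }i\big\}\]
acts on $K[t^{\pm1}][\Lambda]$. It multiplies linear forms on $\ft\oplus\ff$ by $z$, multiplies $t_i$ by $\tau_i$, and fixes $x^\lambda$. We call its eigenvectors \emph{homogeneous}. The bracket has character $z^{-1}$.

\begin{lemma}
\label{lem:T}
The action of $\TT$ commutes with $\Waff$ and preserves each $A_F$.
\end{lemma}
\begin{proof}
The multiplier in \eqref{eq:pert} has character $\prod_i(q_i(\tau)z^{-\beta_i})^{\kappa_i(\lambda,\mu)}=1$, which proves the first claim. By (C1), the second follows if $\TT$ fixes $x_F^{\alpha^\vee}$ for each root $\alpha$ of $G_F$. Suppose that $\alpha$ is a root of $G_i$, and put $n=\alpha(\phi)\in\Z$. Replacing $\chi$ by $s_\alpha\chi$ shows that
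\[\sum_\chi\lfloor\chi(\phi)\rfloor\chi(\alpha^\vee)=\frac n2\sum_\chi\chi(\alpha^\vee)^2\]
for any $W$-stable sublist of $\Psi$. So $x_F^{\alpha^\vee}$ has character $q_i(\tau)z^{-\beta_i}$ raised to the power $n\kappa_i(\alpha^\vee,\alpha^\vee)/2$. This power is an integer, so the character is trivial.
\end{proof}

\subsection{Rees algebras}
Let $\delta$ be the product of the roots of $G$, let $S^\circ=S[1/\delta]$, and let $\fm=(t_0,\ldots,t_s)$. By \eqref{eq:prod}, the module $\bigoplus_\lambda S^\circ[t]\,y_F^\lambda$ is a ring. It is closed under the bracket, since in $\{y_F^\lambda,y_F^\mu\}/y_F^\lambda y_F^\mu$ a weight $\chi$ contributes at most a simple pole, and only when $\chi(\lambda)\chi(\mu)<0$. Let $\widetilde\cG_F$ be its $\fm$-adic completion, and put $\cG_F=\widetilde\cG_F^{\,W_F}$.

Let $\C[\Sigma_F]$ be the ring with basis $y^\lambda$ in which $y^\lambda y^\mu$ is $y^{\lambda+\mu}$ if $\lambda$ and $\mu$ lie in a common cone, and is zero otherwise. Put
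\[\Abar_F=(S\otimes\C[\Sigma_F])^{W_F}.\]
Then $\widetilde\cG_F/\fm=S^\circ\otimes\C[\Sigma_F]$ and $\cG_F/\fm=\Abar_F[1/\delta]$. The \emph{Rees algebra} of $A_F$ is the Poisson algebra
\[\cR_F=A_F[t^{\pm1}]\ \cap\ \bigoplus_\lambda S^\circ[t]\,y_F^\lambda.\]
We write $\cA_F$ for its $\fm$-adic completion.

\begin{lemma}
\label{lem:rees}
The elements $t^{\ell_F(\lambda)}m_{\lambda,f}$ form a basis of $\cR_F$ over $S^{W_F}[t]$. The map $\cR_F/\fm\to\cG_F/\fm$ is injective with image $\Abar_F$.
\end{lemma}
\begin{proof}
Each entry of $\ell_F$ is convex and $W_F$-invariant. The sum of the entries other than the $0$-th is the pairing of the dominant conjugate with the sum of the positive roots of $G_F$. So each lower charge $\mu$ in $m_{\lambda,f}$ satisfies $\ell_F(\mu)\leq\ell_F(\lambda)$ entrywise, and $|\ell_F(\mu)|<|\ell_F(\lambda)|$. By Lemma \ref{lem:reg} its coefficient lies in $S^\circ e_F(\mu)$. Hence $t^{\ell_F(\lambda)}m_{\lambda,f}$ lies in $\cR_F$ and reduces to $\sum_w w(fy^\lambda)$. These reductions form a basis of $\Abar_F$ over $S^{W_F}$.

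Conversely, let $t^nb\in\cR_F$ with $b\in A_F$, and expand $b$ in the basis $m_{\lambda,f}$. Each maximal $\lambda$ in this expansion occurs as a charge of $b$, so $\ell_F(\lambda)\leq n$. The same inequality then holds for the other $\lambda$.
\end{proof}

In particular $\cR_F$ is finitely generated, and $\cR_F[1/t_0\cdots t_s]=A_F[t^{\pm1}]$. Triangularity also gives
\begin{equation}
\label{eq:generic}
A_F[1/\delta]=\Big(\bigoplus_\lambda S^\circ e_F(\lambda)\,x_F^\lambda\Big)^{W_F}.
\end{equation}
Lemma \ref{lem:rees} holds with the same proof after inverting any $W_F$-invariant product of roots of $G$.

\begin{definition}
A \emph{model} at $F$ is a closed, $\TT$-stable Poisson $\C[\ff][[t]]$-subalgebra $\cB\subset\cG_F$ whose associated graded ring, for the filtration induced by the powers of $\fm$ on $\cG_F$, is $\Abar_F[t]$.
\end{definition}

Thus $\cA_F$ is a model. A model is topologically free over $\C[[t]]$, and two models are equal if one contains the other.

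Let $F\leq F'$. By \eqref{eq:prod} there is a restriction map $\widetilde\cG_F\to\widetilde\cG_{F'}$, which modulo $\fm$ is the localization at $y^\nu$. Distinct $W_F$-conjugates of $\nu$ never lie in a common cone, and the stabilizer of $\nu$ is $W_{F'}$. Therefore
\begin{equation}
\label{eq:loc}
\Abar_{F'}=\Abar_F[1/\overline m],\qquad\text{where }\overline m=\sum_{w\in W_F/W_{F'}}y^{w\nu}.
\end{equation}
If $\cB$ is a model at $F$, its completed localization at any lift of $\overline m$ is a model at $F'$. We denote it by $\cB|_{F'}$.

The elements of $\fm\cG_F$ with character $z$ form a pronilpotent Lie algebra. Let $\Gamma_F$ be the corresponding group, defined by the Campbell--Hausdorff formula, and let $\Gamma_F^k$ be the subgroup corresponding to $\fm^k\cG_F$. The quotient $\Gamma_F^k/\Gamma_F^{k+1}$ is central in $\Gamma_F/\Gamma_F^{k+1}$. An element $\exp(h)$ acts on $\cG_F$ by the \emph{Hamiltonian transformation} $\exp\{h,-\}$. This action permutes the models and is compatible with restriction.

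\begin{lemma}
\label{lem:normalizer}
If $\exp(h)\in\Gamma_F$ preserves $\cA_F$, then $h\in\cA_F$.
\end{lemma}
\begin{proof}
Suppose that $h\in\fm^k\cG_F$, and let $\overline h\in\Abar_F[1/\delta]$ be the coefficient in $h$ of a monomial in $t$ of degree $k$. Then $\{\overline h,-\}$ preserves $\Abar_F$. It therefore preserves the localization $\Abar_\sigma=S[\Lambda]$ for each open face $\sigma\geq F$.

Write the restriction of $\overline h$ to $\sigma$ as $\sum h_\lambda y^\lambda$. Brackets with linear forms show that $h_\lambda\in S$ for $\lambda\neq0$. Brackets with $y^\mu$ show that $\partial_\mu h_0\in S$ for all $\mu$, so $h_0$ has no pole along a root hyperplane. Each $\lambda$ lies in the cone of some $\sigma$, and hence $\overline h\in\Abar_F$. We can therefore multiply $\exp(h)$ by the exponential of an element of $\fm^k\cA_F$ so that the product lies in $\Gamma_F^{k+1}$. The lemma follows by induction and completeness.
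\end{proof}

\subsection{Splitting near infinity}
\begin{proposition}
\label{prop:split}
If $F\leq F'$, there is an element $g\in\Gamma_{F'}$ with $g(\cA_F|_{F'})=\cA_{F'}$.
\end{proposition}
\begin{proof}
Write $\cB=\cA_F|_{F'}$, $L=G_{F'}$, $W'=W_{F'}$, and $\ell=\ell_{F'}$. By \eqref{eq:xy},
\begin{equation}
\label{eq:change}
x_{F'}^\lambda=x_F^\lambda\prod_{\chi\in\Psi_F,\ \chi(\nu)<0}\theta_\chi^{-\chi(\lambda)}.
\end{equation}
Let $\xi_i(\lambda)$ be the exponent of $t_i$ in this product. Each $\xi_i$ is a $W'$-invariant linear form on $\ft$. Put $\xi=\sum_i\xi_i$.

\emph{Step 1: we bound the poles of $\cB$.} The elements $\chi$ in \eqref{eq:change} are the weights of two representations of $L\times\Tf$, namely the parts of $N_F$ and of $\operatorname{Lie}G_F$ on which $\nu$ is negative. The $\xi_i$ vanish on the coroots of $L$. So (C3), (C4), and the grading in (C1) give
\[A_F\subset A_{F'}[1/\delta_\nu][t^{\pm1}].\]
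By \eqref{eq:prod} and \eqref{eq:generic} we also have $A_F\subset A_{F'}[1/\delta][t^{\pm1}]$. Let $\delta'$ be the product of the roots of $G$ which are not roots of $L$. The module $A_{F'}$ is free over $S^{W'}$, and no root of $L$ divides $\delta_\nu$. Therefore
\[A_F\subset A_{F'}[1/\delta'][t^{\pm1}].\]
Let $\cC\subset\cG_{F'}$ be the completed Rees algebra of $A_{F'}[1/\delta']$. It contains $\cR_F$, and a lift of $\overline m$ is invertible in it. Hence $\cB\subset\cC$.

\emph{Step 2: we normalize a moment map.} Let $E_i$ be the derivation $t_i\,\partial/\partial t_i$ with $S$ and the $x_F^\lambda$ held fixed, and let $E_i'$ be the same derivation with $S$ and the $x_{F'}^\lambda$ held fixed. By \eqref{eq:change},
\[E_i=E_i'+\{-,\xi_i\}.\]
These are derivations of the bracket, they commute with each other and with $\TT$, and they act diagonalizably on each $\cG_{F'}/\fm^k$. All of them preserve $\cC$, and the $E_i$ preserve $\cB$. The operator $E'=\sum_iE_i'$ multiplies $t^ny_{F'}^\lambda$ by $|n|+|\ell(\lambda)|$. It is therefore invertible on $\fm^k\cC$ for $k\geq1$.

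Choose a lift $\widetilde\xi\in\cB$ of $\xi\in\Abar_{F'}$ which has character $z$ and is killed by all the $E_i$. Suppose that $\widetilde\xi-\xi\in\fm^k\cC$, and put $h=(E')^{-1}(\widetilde\xi-\xi)$. Then $h$ has character $z$ and is killed by the $E_i$, so $\{h,\xi\}=-E'h$. It follows that
\[\exp(h)\,\widetilde\xi\equiv\xi\pmod{\fm^{k+1}\cC}.\]
Iterating, we obtain $g\in\Gamma_{F'}$ which preserves $\cC$, commutes with the $E_i$, and sends $\widetilde\xi$ to $\xi$.

The model $\cB'=g\cB\subset\cC$ contains $\xi$ and is stable under the $E_i$, so it is stable under $E'$. Lift any $f\in S^{W'}$ to $\cB'$ and project the lift to the kernel of $E'$. This kernel meets $\fm\cG_{F'}$ trivially, so the result is $f$ itself. Thus $\cB'$ contains $S^{W'}$. In particular it contains each $\xi_i$, and so it is stable under each $E_i'$.

\emph{Step 3: we identify $\cB'$.} Lift the basis elements $\sum_ww(fy^\lambda)$ of $\Abar_{F'}$ to joint eigenvectors of the $E_i'$ in $\cB'$. The lifts have the form $t^{\ell(\lambda)}m'_{\lambda,f}$, where $m'_{\lambda,f}\in A_{F'}[1/\delta']$ and where $m'_{\lambda,f}-n_{\lambda,f}$ involves only charges $\mu$ with $|\ell(\mu)|<|\ell(\lambda)|$. They form a topological basis of $\cB'$ over $S^{W'}[[t]]$, and any joint eigenvector in $\cB'$ is a finite combination of them. So the $S^{W'}$-span $A'$ of the $m'_{\lambda,f}$ is a Poisson algebra.

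Lemma \ref{lem:reg} applies to both $A'$ and $A_{F'}$, and gives $S_\fp A'=S_\fp A_{F'}$ for each prime factor $\fp$ of $\delta'$. Since $A'\subset A_{F'}[1/\delta']$ and $A_{F'}$ is free, it follows that $A'\subset A_{F'}$. Hence $\cB'\subset\cA_{F'}$, and these two models are equal.
\end{proof}

\section{The special fiber}
\label{sec:special}
The rings $\Abar_F$ glue without any choices. In this section we describe the resulting scheme and compute the groups which control its deformations.

\subsection{Construction of $X_0$}
Glue the schemes $\Spec\C[\Sigma_F]$, for all faces of $V$, along the localizations $\C[\Sigma_F]\to\C[\Sigma_{F'}]$. The result $\widetilde Y$ is a locally finite union of the projective toric varieties $Y_F$ whose polytopes are the closed faces $\overline F$. The group $\Waff$ acts on $\widetilde Y$, and each chart is disjoint from its translates by $\Lambda$. So $Y=\widetilde Y/\Lambda$ is a scheme. It is a finite union of closed subschemes $Y_F$, and hence is proper.

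Fix $c\geq1$ such that $cv\in\Lambda$ for every vertex $v$. If $v$ and $v'$ are vertices of $F$, then $y_F^{c(v'-v)}$ is a $W_F$-invariant unit. By \eqref{eq:prod} these units are multiplicative and are unchanged by restriction. We can therefore define a line bundle by local generators $\mathbf{s}_v$ with
\begin{equation}
\label{eq:bundle}
\mathbf{s}_{v'}=y_F^{c(v'-v)}\,\mathbf{s}_v.
\end{equation}
The group $\Waff$ acts on it by $w\mathbf{s}_v=\mathbf{s}_{wv}$. Its restriction to $Y_F$ is the ample bundle of the polytope $c\overline F$, so $Y$ is projective. Define
\[X_0=(\Spec S\times Y)/W.\]
This scheme is projective over $\Spec S^W$. It is covered by the affine open sets $U_F=\Spec\Abar_F$ for $F\in\cP$, with inclusions given by \eqref{eq:loc}. A nonempty intersection of these sets is again one of them. Each $\Abar_F$ is free over $S^{W_F}$, so $X_0$ is flat over $\Spec S^W$.

The transition functions \eqref{eq:bundle} define an ample line bundle $L_0$ on $X_0$. They are homogeneous, and their characters form a $1$-cocycle for the cover of the alcove by the open stars of its vertices. The nerve of this cover is contractible, so $L_0$ has a $\TT$-linearization, which we fix.

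\subsection{Cohomology}
The groups $H^p(X_0,\cO)$ are computed by the complex with terms
\begin{equation}
\label{eq:complex}
\prod_{F_0<\cdots<F_p\text{ in }\cP}\Abar_{F_p}.
\end{equation}
Each $\Abar_F$ is the direct sum of its charge-zero part $S^{W_F}$ and the part with no component of charge zero. This splits \eqref{eq:complex} into two subcomplexes.

\begin{lemma}
\label{lem:coh}
\begin{enumerate}[label=\upshape(\alph*)]
\item The charge-zero subcomplex of \eqref{eq:complex} has cohomology $(S\otimes\wedge^p\ft^*)^W$, and the complementary subcomplex is acyclic. The same holds with $S^\circ$ in place of $S$.
\item $H^p(\Spec S^\circ\times\widetilde Y,\cO)$ is $S^\circ$ for $p=0$ and vanishes for $p>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Orient the faces and consider the complex of restriction maps
\[0\longrightarrow\cO_{\widetilde Y}\longrightarrow\prod_{\dim F=r}\cO_{Y_F}\longrightarrow\prod_{\dim F=r-1}\cO_{Y_F}\longrightarrow\cdots\longrightarrow\prod_{\dim F=0}\cO_{Y_F}\longrightarrow0,\]
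with cellular signs. On a chart and in charge $\lambda$, the terms after $\cO_{\widetilde Y}$ form the chain complex of the cones containing $\lambda$. This computes the Borel--Moore homology of a vector space, so the complex is a resolution.

Each $\cO_{Y_F}$ has only the constants as cohomology. Therefore $H^p(\widetilde Y,\cO)$ is the Borel--Moore homology of $V$ in degree $r-p$. The same computation with coefficients in $S^\circ$ proves (b). Likewise, by Poincar\'e duality,
\[H^p(Y,\cO)=H^p(V/\Lambda,\C)=\wedge^p\ft^*.\]
This identification is $W$-equivariant, and the left side is concentrated in charge zero. Tensoring with $S$ or $S^\circ$ and taking $W$-invariants gives (a).
\end{proof}

We view an element of $(S\otimes\ft^*)^W$ as an equivariant homomorphism $\Lambda\to S$. For example, $\kappa_i$ denotes the homomorphism $\mu\mapsto\kappa_i(\mu,-)$. The next corollary is where the beta function enters.

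\begin{corollary}
\label{cor:weights}
Suppose that all $\beta_i\geq0$, and let $\mathcal H^p=H^p(X_0,\cO)\otimes\C[t]$.
\begin{enumerate}[label=\upshape(\alph*)]
\item $\mathcal H^2$ has no nonzero element of character $z$.
\item The part of $\mathcal H^1$ of character $z$ is spanned over $\C[q_c]$ by $\kappa_1,\ldots,\kappa_s$.
\item $\mathcal H^1$ and $\mathcal H^2$ have no nonzero $\TT$-invariants.
\end{enumerate}
\end{corollary}
\begin{proof}
By Solomon's theorem \cite{Sol}, $(S\otimes\wedge^p\ft^*)^W$ is the module of $p$-forms on $(\ft\oplus\ff)/W$ relative to $\ff$. The basic invariants have degree at least $2$, so the coefficients in $S$ have degree at least $p$. For $p=1$, the elements with coefficients of degree $1$ are spanned by the $\kappa_i$.

Suppose that a monomial in $t$, multiplied by a form with coefficients of degree $d$, has character $z^j$. Restricting to the subgroup $z=1$ shows that the monomial is $q^n$ for some $n\in\N^s$. Then $j=d+n\cdot\beta\geq p+n\cdot\beta$, which gives all three claims.
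\end{proof}

\section{Gluing}
\label{sec:glue}
From now on we assume that $\beta_i\geq0$ for all $i$. We glue the algebras $\cA_F$ into a formal deformation of $X_0$, and we compute its periods.

\subsection{Existence and uniqueness}
\begin{definition}
A \emph{gluing} is a collection of elements $g_{FF'}\in\Gamma_{F'}$, for $F<F'$ in $\cP$, such that
\[g_{FF'}(\cA_F|_{F'})=\cA_{F'}\qquad\text{and}\qquad g_{F'F''}\,g_{FF'}=g_{FF''}\ \text{ in }\Gamma_{F''}.\]
It is \emph{equivalent} to the gluings $k_{F'}\,g_{FF'}\,k_F^{-1}$, where $k_F\in\Gamma_F$ preserves $\cA_F$.
\end{definition}

Changes of couplings act on gluings. Let $f_1,\ldots,f_s\in\C[[q_c]]$ have no constant term. Let $\rho_F$ be the substitution $t_i\mapsto t_ie^{f_i}$, for $i\geq1$, with $t_0$, $S$, and the $x_F^\lambda$ held fixed. It is a Poisson automorphism which preserves $\cA_F$ and commutes with $\TT$. By \eqref{eq:change}, $\rho_{F'}\rho_F^{-1}$ is the Hamiltonian transformation of $\sum_if_i\xi_i^{FF'}$, where $\xi_i^{FF'}$ is the form $\xi_i$ of the pair $F<F'$. Since $\xi_i^{FF''}=\xi_i^{FF'}+\xi_i^{F'F''}$, the formula
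\begin{equation}
\label{eq:reparam}
g_{FF'}\longmapsto\rho_{F'}(g_{FF'})\cdot\exp\Big(\sum_if_i\,\xi_i^{FF'}\Big)
\end{equation}
takes gluings to gluings.

\begin{theorem}
\label{thm:glue}
Gluings exist. Any two are equivalent after a change of couplings \eqref{eq:reparam}. In particular, if all $\beta_i>0$, there is exactly one gluing up to equivalence.
\end{theorem}
\begin{proof}
Choose elements $g_{FF'}$ as in Proposition \ref{prop:split}. The elements
\[\gamma_{FF'F''}=g_{F'F''}\,g_{FF'}\,g_{FF''}^{-1}\]
preserve $\cA_{F''}$, so by Lemma \ref{lem:normalizer} they are exponentials of elements of $\cA_{F''}$. Suppose that they all lie in $\Gamma^k$. They are central modulo $\Gamma^{k+1}$, so associativity shows that their leading terms form a $2$-cocycle of \eqref{eq:complex} with coefficients in $\fm^k/\fm^{k+1}$. This cocycle has character $z$, so by Corollary \ref{cor:weights}(a) it is the coboundary of a cochain of character $z$. Lift that cochain to elements $b_{FF'}\in\fm^k\cA_{F'}$ of character $z$, and replace $g_{FF'}$ by $\exp(-b_{FF'})g_{FF'}$. All the $\gamma_{FF'F''}$ now lie in $\Gamma^{k+1}$. The process converges to a gluing.

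Suppose that two gluings $g$ and $g'$ agree modulo $\Gamma^k$. By Lemma \ref{lem:normalizer}, the leading terms of $g'_{FF'}g_{FF'}^{-1}$ form a $1$-cocycle of \eqref{eq:complex} of character $z$. By Corollary \ref{cor:weights}(b), its class is a combination of the $\kappa_i$ whose coefficients are polynomials in $q_c$ of degree $k$ in $t$.

For $i\geq1$, the cocycle $\xi_i^{FF'}$ is the coboundary on $V$ of the function $\phi\mapsto\sum_\alpha\lfloor\alpha(\phi)\rfloor\alpha$, where $\alpha$ runs over the roots of $G_i$. Translation by $\mu$ changes this function by $2h_i^\vee\kappa_i(\mu,-)$, so the class of $\xi_i^{FF'}$ is a nonzero multiple of $\kappa_i$. A change of couplings with $f_i\in\fm^k$ therefore makes our cocycle a coboundary, and an equivalence then makes $g$ and $g'$ agree modulo $\Gamma^{k+1}$. This process also converges.
\end{proof}

Fix a gluing. It assembles the $\Spf\cA_F$ into a formal Poisson scheme $\Xhat$ with an action of $\TT$. This formal scheme is flat over $\C[[t]]$ and has special fiber $X_0$.

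\begin{lemma}
\label{lem:L}
The bundle $L_0$ lifts to a $\TT$-linearized line bundle $L$ on $\Xhat$, uniquely up to isomorphism.
\end{lemma}
\begin{proof}
Lift the transition functions to homogeneous elements, one order at a time. The obstructions lie in the $\TT$-invariant part of $\mathcal H^2$, and the choices are parametrized by the invariant part of $\mathcal H^1$. Both vanish by Corollary \ref{cor:weights}(c).
\end{proof}

\subsection{Periods}
Let $\Xhat^\circ\subset\Xhat$ be the open formal subscheme where $\delta\neq0$. It is glued from the $\Spf\cG_F$ by the $g_{FF'}$. Let $\widetilde X$ be glued from the $\Spf\widetilde\cG_F$, for all faces of $V$, by the restriction maps. Its special fiber is $\Spec S^\circ\times\widetilde Y$, and $\Waff$ acts on it by \eqref{eq:pert}.

Let $h\colon\Lambda\to\fm S^\circ[[t]]$ be a $W$-equivariant homomorphism, written $\mu\mapsto h_\mu$. We define the \emph{$h$-twisted} action of $\Waff$ on $\widetilde X$ by multiplying the right side of \eqref{eq:pert} by $\exp(\partial_\lambda h_\mu)$.

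\begin{proposition}
\label{prop:periods}
There is an $h$ such that $\Xhat^\circ$ is Poisson isomorphic to the quotient of $\widetilde X$ by the $h$-twisted action. It satisfies
\[\partial_\lambda h_\mu=\partial_\mu h_\lambda\qquad\text{and}\qquad h=\sum_{0\neq n\in\N^s}q^nh_n,\]
where $h_n\in(S^\circ\otimes\ft^*)^W$ has coefficients of degree $1-n\cdot\beta$.
\end{proposition}
\begin{proof}
Write $g_{FF'}=\exp(\gamma_{FF'}+\gamma'_{FF'})$, where $\gamma$ has charge zero and $\gamma'$ has no component of charge zero. Suppose that $\gamma'\in\fm^k$. Elements of charge zero Poisson-commute, so the leading term of $\gamma'$ is a cocycle. It is a coboundary by Lemma \ref{lem:coh}(a). After changing coordinates on each $\Spf\cG_F$ by an element of $\Gamma_F^k$, we may thus assume that $\gamma'\in\fm^{k+1}$. In the limit $\gamma'=0$, and $\gamma$ is an additive cocycle.

Extend $\gamma$ equivariantly to all pairs of faces of $V$. Since $V$ is contractible, $\gamma_{FF'}=\gamma_{F'}-\gamma_F$ for some $\gamma_F\in\fm S^\circ[[t]]$. We can take this cochain to be $W$-equivariant and of character $z$. The change of coordinates $\exp\{\gamma_F,-\}$ on each chart turns the transition maps into the restriction maps. It turns the action of $\Waff$ into the $h$-twisted action, where $h_\mu$ is, up to sign, the difference $\gamma_{F+\mu}-\gamma_F$. This difference is independent of $F$ and additive in $\mu$. It has character $z$, which gives the stated expansion as in the proof of Corollary \ref{cor:weights}.

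It remains to prove the symmetry. Formula \eqref{eq:bundle} defines a line bundle $\widetilde L$ on $\widetilde X$, whose sections are graded by charge if we give $\mathbf{s}_v$ the charge $cv$. The untwisted action of $\mu$ lifts to $\widetilde L$ and shifts charges by $c\mu$. We lift the twisted action by then multiplying the sections of charge $\lambda$ by $\exp(\partial_\lambda h_\mu)$. The commutator of the lifts of $\mu$ and $\mu'$ is
\[\exp\big(c\,(\partial_{\mu'}h_\mu-\partial_\mu h_{\mu'})\big).\]
By Lemma \ref{lem:coh}(b), the automorphisms of $\widetilde L$ are the units of $S^\circ[[t]]$. These are fixed by $\Lambda$, so the commutator does not depend on the lifts. By the same lemma $\widetilde L$ is isomorphic to the pullback of $L$, since the two bundles have the same special fiber. That pullback has commuting lifts, so the commutator is trivial.
\end{proof}

The symmetry says that each $h_n$ is a closed $1$-form along $\ft$. If $\cF_n$ is a local primitive, then the $h$-twisted multiplier is $\exp(\partial_\lambda\partial_\mu\cF)$, where $\cF$ is the prepotential in the Introduction.

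\begin{corollary}
\label{cor:ham}
The basic invariants of $W$ lift to homogeneous functions $u_1,\ldots,u_r$ on $\Xhat$. These Poisson-commute, and
\[H^0(\Xhat,\cO)=\C[\ff][u_1,\ldots,u_r][[t]].\]
\end{corollary}
\begin{proof}
By Proposition \ref{prop:periods} and Lemma \ref{lem:coh}(a), the functions on $\Xhat^\circ$ modulo $\fm^k$ are $(S^\circ)^W[t]/\fm^k$. So each of them lifts to the next order. The obstruction to lifting a function on $\Xhat$ by one order lies in $H^1(X_0,\cO)\otimes\fm^k/\fm^{k+1}$, and we have just seen that it vanishes after inverting $\delta$. This module is torsion-free by Lemma \ref{lem:coh}(a), so the obstruction is zero. The formula for $H^0$ follows by flatness. Finally, $H^0(\Xhat,\cO)$ embeds in $(S^\circ)^W[[t]]$, where the bracket vanishes.
\end{proof}

\section{The Seiberg--Witten system}
\label{sec:sw}
In this section we use the action of $\TT$ to pass from $\Xhat$ to a projective family, and to transport the local structure of $\Xhat$ to every fiber.

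\subsection{Algebraization}
Let $O=R[u_1,\ldots,u_r]$ and $\widehat O=H^0(\Xhat,\cO)$. The ring $O$ is of finite type over $\C[[q_c]]$, and hence is excellent. The \emph{origin} of $\Spec O$ is the point where the masses, the $u_j$, and the $t_i$ vanish. By a graded $O$-module we mean one which is graded by the characters of $\TT$.

\begin{lemma}
\label{lem:graded}
\begin{enumerate}[label=\upshape(\alph*)]
\item The $\fm$-adic completion of $O$ is $\widehat O$. A finitely generated graded $O$-module is the span of the homogeneous elements of its completion.
\item Every nonempty $\TT$-stable closed subset of $\Spec O$ contains the origin.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the monomials in $\C[\ff][u][t]$ with a given character. Relative to a fixed one, the $t$-part of such a monomial changes by $q^n$ with $n\in\Z^s$, and its degree in the other variables changes by $-n\cdot\beta$. So every $n_i$ is bounded below, and $n_i$ is also bounded above when $\beta_i>0$. By Dickson's lemma, all these monomials are obtained from finitely many of them by multiplying by monomials in $q_c$.

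Each eigenspace of $\widehat O$ is therefore a finite $\C[[q_c]]$-module contained in $O$, on which the $\fm$-adic and $q_c$-adic topologies agree. This gives (a) for free modules, and hence for their quotients. The invariant part of $O$ is the local ring $\C[[q_c]]$. A homogeneous element which is nonzero at the origin is therefore a unit, which gives (b).
\end{proof}

Replace $L$ by a power, so that $H^p(X_0,L_0^n)=0$ for $p,n\geq1$ and the section ring of $L_0$ is generated in degree one. By flatness, $H^0(X_0,L_0^n)$ is a free $S^W$-module with a homogeneous basis. This lifts to a homogeneous basis of $H^0(\Xhat,L^n)$ over $\widehat O$. The span $Q_n$ of the homogeneous elements of $H^0(\Xhat,L^n)$ is then a free $O$-module of finite rank. The algebra $Q=\bigoplus_nQ_n$ is generated in degree one modulo $\fm$. By Lemma \ref{lem:graded}(b), applied to the supports of the cokernels of $Q_1^{\otimes n}\to Q_n$, it is generated in degree one. We define
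\[\pi\colon\cX=\Proj Q\longrightarrow\Spec O=\mathbb{A}^r_R.\]
This morphism is flat and projective, and the completion of $\cX$ along $t=0$ is $\Xhat$.

By the theorem on formal functions and Lemma \ref{lem:graded}(a), every homogeneous section over $\Xhat$ of an equivariant coherent sheaf on $\cX$ extends uniquely to $\cX$. We apply this to $\cO_\cX$ and to the duals of $\wedge^2\Omega_{\cX/R}$, $\wedge^3\Omega_{\cX/R}$. We find that $\pi_*\cO_\cX=O$, that the bracket extends to $\cX$, that the extension satisfies the Jacobi identity, and that $\{u_i,u_j\}=0$ on $\cX$.

\subsection{The fibers}
\begin{theorem}
\label{thm:main}
Let $X$ be the fiber of $\cX$ over a geometric point of $\Spec R$ where $t_0\cdots t_s\neq0$.
\begin{enumerate}[label=\upshape(\alph*)]
\item Every point of $X$ has an \'etale neighborhood in common with the fiber of some $\cM(G_F,N_F)$ over the same masses.
\item $X$ is irreducible of dimension $2r$. Its Poisson bracket is nondegenerate on the smooth locus, and it has symplectic singularities.
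\item The general fiber of $\pi\colon X\to\mathbb{A}^r$ is a Lagrangian abelian variety contained in the smooth locus.
\item If all $\beta_i>0$, the restriction of $\cX$ to $t_0\cdots t_s\neq0$ is pulled back from a family over $\ff\times(\C^*)^s$, with coordinates the masses and the $q_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\pi$ is proper, Lemma \ref{lem:graded}(b) implies that every nonempty $\TT$-stable closed subset of $\cX$ contains a closed point of $X_0$. Let $Z_F=\Spec(\cR_F\otimes_{\C[\ff][t]}R)$. At a closed point $x\in U_F$, the complete local rings of $\cX$ and $Z_F$ are isomorphic as Poisson $R$-algebras.

(a) By Artin approximation \cite{Art}, in the form valid over an excellent base \cite[Tag 0CAV]{Stacks}, schemes of finite type over $R$ with isomorphic complete local rings have a common \'etale neighborhood over $R$. The set of points of $\cX$ which have such a neighborhood in common with some $Z_F$ is open and $\TT$-stable, and it contains the closed points of $X_0$. So it is all of $\cX$. The claim follows because $\cR_F[1/t_0\cdots t_s]=A_F[t^{\pm1}]$.

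(b) By (a) and (C5), $X$ is normal of dimension $2r$ and has rational Gorenstein singularities \cite{Bea}. The fibers of $\pi$ are connected because $\pi_*\cO_\cX=O$. So $X$ is connected, and hence irreducible.

Let $D\subset\cX$ be the locus where $t_0\cdots t_s\neq0$, where $\cX$ is smooth over $R$, and where the bracket is degenerate. If $D$ is nonempty, its closure contains a closed point $x$ of some $U_F$. By faithful flatness, the spectrum of the complete local ring at $x$ has a point lying over $D$. The three conditions defining $D$ can be read from this complete local ring, its continuous differentials over $R$, and its bracket. They therefore hold at a point of $Z_F$, which contradicts (C5). So the smooth locus of $X$ is symplectic. By Namikawa's criterion \cite[Theorem 6]{Nam}, a variety with rational Gorenstein singularities and a symplectic form on its smooth locus has symplectic singularities.

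(c) Let $X'\to X$ be a functorial resolution \cite{Kol}. The Hamiltonian vector fields $v_j$ of the $u_j$ lift to $X'$, the symplectic form extends to a regular form $\omega$ on $X'$, and the contraction of $\omega$ with $v_j$ is $\pm du_j$. A general fiber $Z$ of $X'\to\mathbb{A}^r$ is smooth, projective, and connected of dimension $r$, and the $du_j$ are independent at each of its points. The $v_j$ are then independent along $Z$. They commute and are tangent to $Z$ because $\{u_i,u_j\}=0$. So $Z$ is an abelian variety on which $\omega$ vanishes.

The preimage in $X'$ of the singular locus of $X$ is a proper closed subset preserved by the $v_j$. Its intersection with $Z$ is therefore empty or all of $Z$, and for general $Z$ it is empty. So $Z$ maps isomorphically onto the corresponding fiber of $\pi$.

(d) In this case $R=\C[\ff][t]$. The map $t\mapsto q$ from $(\C^*)^{s+1}$ to $(\C^*)^s$ is a torsor for the subgroup $z=1$ of $\TT$. This subgroup acts on $\cX$ and on its ample line bundle, and it preserves the bracket and the $u_j$. So all of these descend.
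\end{proof}

By Theorem \ref{thm:glue} and Lemma \ref{lem:L}, the Poisson scheme $\cX$ in (d) depends only on $G$, $N$, and $\Tf$. This completes the proof of the theorem stated in the Introduction.

\begin{example}
Let $N$ be the adjoint representation, with $\Tf$ trivial, so that all $\beta_i=0$. Then $A(G_F,N_F)=S[\Lambda]^{W_F}$ by \cite[Section 6]{BFN}, and $g_{FF'}=1$ is a gluing. The multiplier \eqref{eq:pert} is $\prod_iq_i^{\kappa_i(\lambda,\mu)}$, and there are no instanton corrections. The system is the quotient by $W$ of the product of $\ft$ with a constant abelian variety, as expected for the $\mathcal N=4$ theory.
\end{example}

\begin{example}
Let $G=SL_2$ and $N=0$. The parameter $t_0$ plays no role, so we write $t=t_1$ and $q=t^4$. Let $a\in\ft^*$ be the positive root and let $x=x^{\alpha^\vee}$. The poset $\cP$ has two vertices and one edge. The edge has coordinates $a$ and $y=t^2x/a^2$.

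The Rees algebra at the vertex $0$ is generated by $a^2$ and the elements
\[P=t^2\,\frac{x-2+x^{-1}}{a^2},\qquad P'=t^2\,\frac{x-x^{-1}}{a}.\]
In the proof of Proposition \ref{prop:split} we have $\xi=a$, and we may take $\widetilde\xi=p=P'/P$. A direct computation gives
\[\{P,p\}=2P\qquad\text{and}\qquad a^2=p^2-4t^2/P.\]
The resulting $g$ sends $p$ to $a$. The element $g(P)$ therefore has charge $\alpha^\vee$. It is also an eigenvector of $E_1$ congruent to $y$ modulo $t$, so $g(P)=y$. Thus $g(a^2)=a^2-4t^2y^{-1}$.

At the other vertex the same formulas hold with $y$ replaced by $y^{-1}$. There are no cocycle conditions, so these two transformations form a gluing. The function
\[u=a^2-4t^2(y+y^{-1})\]
on the edge extends to both vertices; at $0$ it is $g(a^2-4t^2P)$. Setting $w=ay$, we obtain
\[w^2=4t^2y^3+uy^2+4t^2y,\]
which is the Seiberg--Witten curve of the pure theory \cite{SW2}. For small $q$ the inverse of its $j$-invariant is asymptotic to $q^2/u^4$, in agreement with the period $q^2/a^8$ given by \eqref{eq:pert}.
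\end{example}

\end{document}
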